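\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\wF}{\widetilde F}
\newcommand{\wH}{\widetilde H}
\newcommand{\wA}{\widetilde A}
\newcommand{\heat}{(\partial_t-\widetilde\Delta)}

\begin{document}

\title[Uniqueness and non-uniqueness for mean curvature flow]{Sharp uniqueness for non-compact mean curvature flow and non-uniqueness for entire graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a properly immersed mean curvature flow, in any codimension, is determined by its initial value among flows with $|A|\le\beta(t)\omega(r)$, where $\beta,\omega$ are monotone, $\int_0\beta\,dt<\infty$ and $\int^\infty dr/\omega=\infty$. For one of the two flows being compared, a bound on the mean curvature is enough. The condition on $\omega$ is optimal. We also show that uniqueness without curvature bounds fails even for entire graphs: for each $n\ge2$, there is a smooth function on $\R^n$ from which uncountably many smooth graphical mean curvature flows start.
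\end{abstract}

\maketitle

\section{Introduction}

Let $F_0:\Sigma^n\to M$ be an immersion into a Riemannian manifold. A mean curvature flow (MCF) starting at $F_0$ is a family of immersions $F:\Sigma\times[0,T]\to M$ with $\partial_tF=H$ and $F(\cdot,0)=F_0$. For closed $\Sigma$, short time existence and uniqueness are classical. For non-compact $\Sigma$, both depend on what happens at infinity.

Ecker and Huisken \cite{EH1,EH2} proved that every locally Lipschitz entire graph in $\R^{n+1}$ has a graphical evolution for all time, whatever its growth. This evolution is unique when $n=1$ \cite{ChouZhu,DS}, and when the initial function is convex at infinity \cite{BCL}. Daskalopoulos and S\'aez \cite{DS} also proved uniqueness among rotationally symmetric solutions, and among proper solutions with a lower bound on the second fundamental form. They record the general case as an open question.

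For immersions of any codimension, Chen and Yin \cite{CY} proved uniqueness among complete flows with bounded second fundamental form, when $M$ has bounded geometry. Lee and Ma \cite[Theorem 1.1]{LM} allowed unbounded curvature. With $r$ the distance to a point of $M$, they showed that two flows $F,\wF$ starting at a proper immersion $F_0$ agree if
\begin{equation}\label{LMbound}
|A|^2+|\wA|^2\le \frac Lt\,r^{2-\epsilon}(F_0)
\end{equation}
for some $L,\epsilon>0$. They assume in addition that both flows are uniformly continuous in time, that both induced metrics are uniformly equivalent to the initial one, and that the volume of $F_0$ grows at most like $e^{Dr^2}$. They also require a positive injectivity radius and bounds on $\bar R,\bar\nabla\bar R,\bar\nabla^2\bar R$ for $M$. For the Ricci flow, uniqueness under the sole curvature bound $|Rm|\le L/t$ was proved later by Lee \cite{Lee}.

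Our first result is the following.

\begin{thm}\label{main}
Let $\omega:[0,\infty)\to[1,\infty)$ be non-decreasing and let $\beta:(0,T]\to[1,\infty)$ be non-increasing, with
\begin{equation}\label{osgood}
\int_0^\infty\frac{dr}{\omega(r)}=\infty,\qquad \int_0^T\beta(t)\,dt<\infty .
\end{equation}
Let $(M,h)$ be a complete Riemannian manifold whose sectional curvatures satisfy $|\sec|\le\omega(r)^2$, where $r$ is the distance to a fixed point. Let $F,\wF:\Sigma\times[0,T]\to M$ be smooth MCFs starting at the same proper immersion $F_0$. If
\begin{equation}\label{hyp}
|A|\le\beta(t)\,\omega(r(F)),\qquad |\wH|\le\beta(t)\,\omega(r(\wF))
\end{equation}
for $t>0$, then $F=\wF$.
\end{thm}

This contains \cite[Theorem 1.1]{LM}. Indeed, integrating \eqref{LMbound} in time gives $d_M(F,F_0)\le Cr^{1-\epsilon/2}(F_0)$, hence $r(F_0)\le C(1+r(F))$, and likewise for $\wF$. So \eqref{hyp} holds with $\beta=Ct^{-1/2}$ and $\omega=C(1+r)$. The assumptions on uniform continuity, metric equivalence, volume growth, injectivity radius and derivatives of $\bar R$ are all removed. The endpoint $\epsilon=0$ is reached, with $r$ evaluated along the flow, and one may even allow
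\[
|A|\le Ct^{-\alpha}(1+r)\log(2+r),\qquad \alpha<1 .
\]
As in \cite{LM}, but not \cite{CY}, we assume that $F_0$ is proper.

The condition on $\omega$ has the form of T\"acklind's condition for the heat equation \cite{Ta}. The next theorem shows that it cannot be weakened at all, and that $\alpha=1$ is not allowed. A \emph{proper flow} is a smooth motion by mean curvature whose space-time track is properly immersed, with no parametrization fixed (Definition \ref{properflow}). Theorem \ref{main} holds for these as well, by Remark \ref{reparam}.

\begin{thm}\label{sharp}
Let $\omega:[0,\infty)\to[1,\infty)$ be non-decreasing with $\int_0^\infty dr/\omega<\infty$. There are a proper embedding $F_0:\R\sqcup\R\to\R^2$ and two different smooth MCFs $F,\wF$ on $[0,1]$ starting at $F_0$, such that
\[
|A|\le C,\qquad |\wA|\le C\omega(|\wF|).
\]
If $\omega(r)=e^r$, then also $|\wA|\le C/t$. There are likewise two different proper flows starting at $F_0$ which satisfy these bounds.
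\end{thm}

Products with $\R^{n-1}$ give examples in every dimension and codimension. The initial curve has a cusp of finite area, which the second flow closes at once. This phenomenon is due to Ilmanen \cite[Example 7.3]{Il}; see also \cite{Pe}, \cite{BBF} and the references there. What we add is the curvature estimate with the exact rate.

Closing a cusp changes the topology. Peachey \cite{Pe} found non-uniqueness with no such change, on a surface whose curvature is unbounded below. One could still hope that in Euclidean space a proper flow of fixed topology is unique with no curvature hypothesis. Our last result disproves this, and answers the question on entire graphs in the negative.

\begin{thm}\label{graphs}
For every $n\ge2$ there is a smooth function $u_0:\R^n\to[0,\infty)$ such that the equation
\begin{equation}\label{gmcf}
u_t=\Big(\delta_{ij}-\frac{u_iu_j}{1+|Du|^2}\Big)u_{ij}
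\end{equation}
has uncountably many solutions $u\in C^\infty(\R^n\times[0,\infty))$ with $u(\cdot,0)=u_0$.
\end{thm}

Thus uniqueness for all entire graphs holds exactly when $n=1$. In both constructions the time slices of the proper flows are complete, but we do not claim that every point is reached by a normal trajectory from the initial slice. We do not decide whether two solutions of $\partial_tF=H$ in Euclidean space can differ when both are proper maps on $\Sigma\times[0,T]$.

The proof in \cite{CY} uses the De Turck trick, and the proof in \cite{LM} uses Kotschwar's energy method \cite{Ko}. We use instead a scalar maximum principle for the distance from $\wF$ to a sheet of $F$. It rests on an inequality for the squared distance function, which in Euclidean space goes back to Ambrosio and Soner \cite{AS}. Where the curvatures are at most $K$, we truncate the distance at the scale $1/K$ and get a bounded function $f$ with $\heat f\le CK^2f$. Such a function can grow at the rate $K^2$, but it spreads only with speed $CK$. This is why we need $\beta$, and not $\beta^2$, to be integrable. Theorem \ref{graphs} is proved with explicit barriers.

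Section 2 contains the notation and the results that we quote. In section 3 we lift $\wF$ to the normal bundle of $F$, and in section 4 we prove the main local estimate. Theorems \ref{main} and \ref{sharp} are proved in section 5. Theorem \ref{graphs} is proved in section 6, which depends only on section 2.

\section{Preliminaries and notation}

We write $\langle\cdot,\cdot\rangle$ and $\bar\nabla$ for the metric and connection of $M$. The second fundamental form, mean curvature vector, gradient and Laplacian of $F(\cdot,t)$ are $A,H,\nabla,\Delta$, and those of $\wF(\cdot,t)$ carry a tilde. Smoothness always includes $t=0$. If $\varphi$ is a smooth function on an open subset of $M\times[0,T]$, then along any MCF
\begin{equation}\label{chain}
(\partial_t-\Delta)\big[\varphi(F,t)\big]=\partial_t\varphi-\tr_S\bar\nabla^2\varphi ,
\end{equation}
where $\tr_S$ is the trace over the tangent space $S$ of the immersion.

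\begin{lem}\label{proper}
Under the assumptions of Theorem \ref{main}, $F$ and $\wF$ are proper maps on $\Sigma\times[0,T]$.
\end{lem}

\begin{proof}
Let $\Theta(r)=\int_0^rds/\omega(s)$. Since $|H|\le\sqrt n|A|$, the function $\Theta(r(F(x,\cdot)))$ varies by at most $\sqrt n\int_0^T\beta$ on $[0,T]$. The same holds for $\wF$. The lemma follows because $\Theta(r)\to\infty$ as $r\to\infty$ and $F_0$ is proper.
\end{proof}

\begin{dfn}\label{properflow}
A \emph{proper flow} is a smooth proper map $(F,t):\mathcal S^{n+1}\to M\times[0,T]$ such that $t$ is a submersion, $\partial\mathcal S=t^{-1}\{0,T\}$, $F$ immerses each level set of $t$, and there is a vector field $V$ on $\mathcal S$ with $dt(V)=1$ and $dF(V)=H$.
\end{dfn}

\begin{rem}\label{reparam}
The last condition says that the normal velocity is $H$. For instance, the graph of a smooth entire solution of \eqref{gmcf} is a proper flow. If a proper flow satisfies $|H|\le C\beta(t)\omega(r)$ and \eqref{osgood} holds, then by the proof of Lemma \ref{proper} each integral curve of $V$ stays in a compact set. So $V$ identifies $\mathcal S$ with $t^{-1}(0)\times[0,T]$, and $F$ becomes a MCF. Hence Theorem \ref{main} applies to proper flows, and gives uniqueness up to reparametrization.
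\end{rem}

In the examples we use the following standard facts from the work of Ecker and Huisken.

\begin{itemize}
\item[(E1)] If $u_0\in C^\infty(\R^n)$ has bounded derivatives of every positive order, then \eqref{gmcf} has a smooth solution on $\R^n\times[0,\infty)$ with initial value $u_0$, whose derivatives of positive order are bounded on bounded time intervals \cite{EH1}. By the maximum principle, $\sup(u-u')$ is non-increasing in time for any two such solutions.
\item[(E2)] Suppose that the unit normal of a proper flow of hypersurfaces in $\R^{n+1}$ satisfies $\langle\nu,e\rangle\ge1/a>0$ in $B(X,\ell)\times[0,T]$ for a fixed unit vector $e$. Suppose that $\ell^{i+1}|\nabla^iA|\le a$ in $B(X,\ell)\times\{0\}$ for $i\le m$. Then $\ell^{m+1}|\nabla^mA|\le C(n,m,a)$ in $B(X,\ell/2)\times[0,T]$. These are the interior estimates of \cite[\S3]{EH2}, in the form which includes the initial time.
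\item[(E3)] Let $u^j$ be solutions as in (E1). Suppose that on each compact set $u^j(\cdot,0)$ equals a fixed $u_0\in C^\infty(\R^n)$ for large $j$. Then a subsequence converges in $C^\infty_{loc}(\R^n\times[0,\infty))$ to a solution with initial value $u_0$. This follows from (E2) and the local height and gradient estimates, as in \cite[\S5]{EH2}.
\end{itemize}

\section{Lifting $\wF$ to the normal bundle of $F$: Basic estimates}

Let $F,\wF$ be smooth MCFs starting at $F_0$. Let $\mathcal N$ be the bundle of triples $(p,t,v)$, where $v$ is normal to $F(\cdot,t)$ at $p$. Define
\[
\Phi:\mathcal N\to M\times[0,T],\qquad \Phi(p,t,v)=(\exp_{F(p,t)}v,\,t).
\]
Let $\mathcal U\subset\mathcal N$ be the open set on which $\Phi$ is a local diffeomorphism. It contains the zero section. Each point of $\mathcal U$ determines a local inverse of $\Phi$, and hence a smooth function $\eta=\frac12|v|^2\circ\Phi^{-1}$ near its image.

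\begin{lem}\label{distance}
There are constants $c\in(0,1/4]$ and $C=C(n)$ with the following property. Let $(p,t,v)\in\mathcal N$ and $K>0$. Suppose that $|A|(p,t)\le K$, that $K|v|\le2c$, and that $|\sec|\le K^2$ along $\gamma(s)=\exp_{F(p,t)}(sv)$, $0\le s\le1$. Then $(p,t,v)\in\mathcal U$, and at $(\gamma(1),t)$ we have
\[
|\bar\nabla\eta|^2=2\eta,\qquad \partial_t\eta-\tr_S\bar\nabla^2\eta\le CK^2\eta
\]
for every $n$-dimensional subspace $S\subset T_{\gamma(1)}M$.
\end{lem}

\begin{proof}
Put $\kappa=K|v|$, and identify the tangent spaces of $M$ along $\gamma$ by parallel transport. Let $P$ and $Q$ be the orthogonal projections onto the tangent and normal spaces of $F(\cdot,t)$ at $p$. Define a symmetric endomorphism $B$ by $\langle Ba,b\rangle=\langle A(Pa,Pb),v\rangle$. Then
\[
QB=0,\qquad -\kappa P\le B\le\kappa P,\qquad \tr B=\langle H,v\rangle .
\]
For fixed $t$, the normal connection identifies a variation of $(p,v)$ with a vector $a\in T_{\gamma(0)}M$. The resulting Jacobi field along $\gamma$ is $J(s)a$, where
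\[
J(0)=P,\qquad J'(0)=Q-B,\qquad J''=-\mathcal R(s)J,\qquad \|\mathcal R(s)\|\le\kappa^2 .
\]
Therefore, in operator norm and with absolute constants,
\[
J(1)=I-B+O(\kappa^2),\qquad J'(1)=Q-B+O(\kappa^2).
\]
If $c$ is small, then $J(1)$ is invertible, so $(p,t,v)\in\mathcal U$.

Since $\eta$ is the energy of $\gamma$, the first variation formula gives $\bar\nabla\eta=\gamma'(1)$ and $\partial_t\eta=-\langle v,H\rangle=-\tr B$. Differentiating the first identity,
\[
\bar\nabla^2\eta=J'(1)J(1)^{-1}=(Q-B)(I+B)+O(\kappa^2)=Q-B+O(\kappa^2).
\]
Let $P_S$ be the orthogonal projection onto $S$, and let $\vartheta=\tr(P_SQ)\ge0$. Both $P$ and $P_S$ have rank $n$, so $\tr((I-P_S)P)=n-\tr(P_SP)=\vartheta$. It follows that
\[
\partial_t\eta-\tr_S\bar\nabla^2\eta=-\vartheta-\tr\big((I-P_S)B\big)+O(n\kappa^2)\le-\vartheta+\kappa\vartheta+O(n\kappa^2).
\]
Since $\kappa\le1$ and $\kappa^2=2K^2\eta$, the lemma follows.
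\end{proof}

Let $\mathcal G$ be the set of $(x,t)\in\Sigma\times[0,T]$ for which the path $s\mapsto(\wF(x,s),s)$, $0\le s\le t$, has a continuous lift under $\Phi$ to $\mathcal U$ starting at $(x,0,0)$. Lifts under a local diffeomorphism are unique. We denote the endpoint by
\[
\xi(x,t)=(\psi(x,t),t,v(x,t)),\qquad\text{so that}\quad \wF(x,t)=\exp_{F(\psi(x,t),t)}v(x,t).
\]
Covering a lifted path by finitely many open sets on which $\Phi$ is invertible, one sees that $\mathcal G$ is relatively open and that $\xi$ is smooth. If a lift defined on $[0,t)$ stays in a compact subset of $\mathcal U$, then it extends to $[0,t]$, by inverting $\Phi$ near an accumulation point.

\section{Main estimate}

Let $\rho=\sqrt{1+r^2}$. The following estimate uses curvature bounds only on a shrinking ball.

\begin{prop}\label{local}
There is $\Lambda=\Lambda(n)\ge2$ with the following property. Let $F,\wF$ be smooth MCFs starting at $F_0$ which are proper maps on $\Sigma\times[0,T]$. Let $K,R:[0,T]\to[1,\infty)$ be smooth, with $K'\le0$ and $R'=-\Lambda K$. Suppose that for each $t$,
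\[
|\sec|\le K(t)^2,\qquad |A|\le K(t),\qquad |\wH|\le K(t)
\]
at the points of $M$, of $F(\cdot,t)$ and of $\wF(\cdot,t)$, respectively, which lie in $\{r\le R(t)+2\}$. If $\rho(\wF(x,t))<R(t)$, then $(x,t)\in\mathcal G$ and
\begin{equation}\label{decay}
|v(x,t)|^2\le W(x,t):=\exp\Big(K(t)\big[\rho(\wF(x,t))-R(t)\big]\Big).
\end{equation}
\end{prop}

\begin{proof}
Let $\delta(t)=c/K(t)\le1/4$, which is non-decreasing. The set $D=\{W\le1\}$ is compact. The function $s\mapsto\rho(\wF(x,s))-R(s)$ is Lipschitz, and its derivative is at least $(\Lambda-1)K>0$ almost everywhere on the set where it is less than $2$. Hence
\begin{equation}\label{shrink}
(x,t)\in D,\ s<t\quad\Longrightarrow\quad W(x,s)<1 .
\end{equation}
Let $D'$ be the set of $(x,t)\in D\cap\mathcal G$ such that $|v(x,s)|<2\delta(s)$ for all $s\le t$. It is relatively open in $D$ and contains $D\cap\{t=0\}$. On $\mathcal G$ define
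\[
w=|v|^2/\delta^2,\qquad f=1-(1-w)_+^3 .
\]
Then $f$ is $C^2$ and $\min\{w,1\}\le f\le1$.

\emph{Step 1: differential inequalities.} At a point of $D'$, the geodesic determined by $\xi$ lies in $\{r\le R+1\}$, so Lemma \ref{distance} applies. Near that point $|v|^2=2\eta(\wF,t)$. Using \eqref{chain} for $\wF$ and $\delta'\ge0$, we get
\[
\heat w\le CK^2w,\qquad |\widetilde\nabla w|^2\le4c^{-2}K^2w .
\]
Thus there is $C_1=C_1(n)$ such that on $D'$,
\begin{equation}\label{sub}
\heat f=3(1-w)_+^2\heat w+6(1-w)_+|\widetilde\nabla w|^2\le C_1K^2f .
\end{equation}

By Hessian comparison, $\bar\nabla^2\rho\le(1+K)h$ in the barrier sense on $\{r\le R\}$. So at each point of this set, $\rho$ has a smooth upper support function with gradient of length at most $1$ and Hessian at most $3Kh$. If $\rho$ is replaced by this function, then \eqref{chain} gives, at a given point of $D$,
\begin{equation}\label{super}
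\heat W\ge\big[K'(\rho-R)+\Lambda K^2-3nK^2-K^2\big]W\ge C_1K^2W .
\end{equation}
Here we used $K'(\rho-R)\ge0$ and chose $\Lambda=C_1+3n+1$.

\emph{Step 2: if $D\cap\{t\le t_0\}\subset D'$, then $f\le W$ on this set.} Otherwise $e^{-\mu t}(f-W)$, with $\mu=C_1K(0)^2+1$, has a positive maximum there. At the maximum point $t>0$, since $f=0$ initially. Also $W<f\le1$, so the point is not on the lateral boundary of $D$. It remains a local maximum when $\rho$ is replaced by an upper support function. By \eqref{sub} and \eqref{super},
\[
0\le\heat(f-W)-\mu(f-W)\le(C_1K^2-\mu)(f-W)<0
\]
at this point, a contradiction.

\emph{Step 3: $D'=D$.} If not, choose $(x_1,t_1)$ in the compact set $D\setminus D'$ with $t_1$ least. Then $t_1>0$. By Step 2 and \eqref{shrink}, we have $f(x_1,s)<1$, that is $|v(x_1,s)|<\delta(s)$, for all $s<t_1$. So $\xi(x_1,s)$ stays in
\[
\mathcal C=\{(p,t,v)\in\mathcal N:\ r(F(p,t))\le R(t)+1,\ |v|\le\delta(t)\}.
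\]
This set is compact because $F$ is proper, and it lies in $\mathcal U$ by Lemma \ref{distance}. Hence the lift extends to $s=t_1$ with endpoint in $\mathcal C$. Then $(x_1,t_1)\in D'$, a contradiction.

We conclude that $f\le W$ on $D$. Where $W<1$, this gives $|v|^2\le w\le f\le W$.
\end{proof}

\section{Proof of Theorem \ref{main} and Theorem \ref{sharp}}

\begin{proof}[Proof of Theorem \ref{main}]
Replace $\omega(r)$ by a smooth average of its values on $[r,r+1]$. Replace $\beta(t)$ by $t^{-1/2}$ plus a smooth average of its values on $[t/2,t]$. All hypotheses are preserved. So we may assume that $\omega,\beta$ are smooth and that $\beta(t)\to\infty$ as $t\to0$.

Fix a large $R_0$. By Lemma \ref{proper}, the sets $\{r(F)\le R_0+2\}$ and $\{r(\wF)\le R_0+2\}$ are compact. Choose $\tau\in(0,T)$ so small that $\beta(\tau)$ bounds $|A|$ on the first set and $|\wH|$ on the second. Put $b(t)=\beta((t+\tau)/2)$. This function is smooth and non-increasing on $[0,T]$. We have $b(t)\ge\beta(\tau)$ for $t\le\tau$, and $b(t)\ge\beta(t)$ for $t\ge\tau$. So \eqref{hyp} holds on these two sets with $b$ in place of $\beta$. Define $R$ and $K$ by
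\[
R'=-\Lambda K,\qquad K=b(t)\,\omega(R+2),\qquad R(0)=R_0 .
\]
Then
\[
\int_{R(t)}^{R_0}\frac{ds}{\omega(s+2)}=\Lambda\int_0^tb\le2\Lambda\int_0^T\beta ,
\]
and the right side does not depend on $R_0$ or $\tau$. By \eqref{osgood}, $R$ is defined and at least $1$ on $[0,T]$ when $R_0$ is large, and $R(T)\to\infty$ as $R_0\to\infty$. Moreover $K\ge1$ is non-increasing, so Proposition \ref{local} applies.

Fix $(x,t)$. For large $R_0$ we obtain $(x,t)\in\mathcal G$ and
\[
|v(x,t)|^2\le\exp\big(\rho(\wF(x,t))-R(T)\big).
\]
The lift does not depend on $R_0$, so $v\equiv0$. Thus $\wF(x,t)=F(\psi(x,t),t)$ with $\psi$ smooth and $\psi(x,0)=x$. Each $\psi(\cdot,t)$ is a local diffeomorphism, since $\wF(\cdot,t)$ is an immersion. Hence $\wH(x,t)=H(\psi(x,t),t)$. Differentiating in $t$ now gives $F_*(\partial_t\psi)=0$. So $\psi(x,t)=x$ and $F=\wF$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
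In this proof $(x,y)$ are the coordinates of $\R^2$. Constants may depend on $\omega$, but not on the index $j$ below.

\emph{Step 1: the initial curve and the first flow.} Extend $\omega$ by $\omega(0)$ on the negative axis. Let $q$ be the convolution of $1/\omega$ with the probability density $2/(\pi\cosh2x)$. Then $0<q\le1$ and
\begin{equation}\label{q}
-2q\le q'<0,\qquad |q^{(m)}|\le C_mq,\qquad q\ge\frac1{2\omega},\qquad\int_0^\infty q<\infty .
\end{equation}
Let $q_1$ be smooth and non-increasing, with $q_1=0$ for $x\ge0$ and $q_1=-x-1$ for $x\le-2$. Then $g=q+q_1$ is a decreasing diffeomorphism from $\R$ onto $(0,\infty)$, with bounded derivatives of every positive order. Let $F_0$ parametrize $\Gamma_0=\{|y|=g(x)\}$.

By (E1) and Remark \ref{reparam}, evolving the two graphs $y=\pm g(x)$ separately gives a proper flow of bounded curvature, parametrized by a MCF $F$. On each of its time slices, $x$ is unbounded above.

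\emph{Step 2: approximations to the second flow.} We can also write $\Gamma_0$ as the graph $x=U_0(y):=g^{-1}(|y|)$, $y\ne0$. Choose smooth functions $\chi_j$ with $0\le\chi_j'\le1$, such that $\chi_j(s)=s$ for $s\le j$ and $\chi_j$ is constant for $s\ge j+1$. Then $\chi_j(U_0)$ extends smoothly across $y=0$. Let $U=U^j(y,t)$ be the solution given by (E1) with this initial value, and let $\Gamma^j_t$ be its graph. Put
\[
\theta=-\arctan U_y,\qquad \mathcal L=\partial_t-(1+U_y^2)^{-1}\partial_y^2 .
\]
Then $U_t=-\theta_y$ and $\mathcal LU=\mathcal L\theta=0$. By the maximum principle, $U$ is even in $y$, $0\le\theta<\pi/2$ for $y\ge0$, and $U(0,t)=\max U(\cdot,t)$ is non-increasing.

We claim that
\begin{equation}\label{angle}
|\theta|\le C_*\,|y|/q(U)\qquad\text{for }0\le t\le1 .
\end{equation}
Let $\lambda=1/q$. By \eqref{q}, $\lambda\ge1$, $\lambda'\ge0$ and $\lambda''\le C_0\lambda$ for some $C_0>0$. For $y\ge0$ we have $U_y\le0$, so $Z=12e^{C_0t}y\lambda(U)$ satisfies
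\[
\mathcal LZ=12e^{C_0t}\Big(C_0y\lambda-\frac{y\lambda''U_y^2+2\lambda'U_y}{1+U_y^2}\Big)\ge0 .
\]
Clearly $\theta\le Z$ for $y=0$ and for $y\ge1$. At $t=0$, if $\theta(y)>0$ then $U_0\le j+1$, so $|U-U_0|\le1$. Hence $y\ge q(U_0)\ge e^{-2}q(U)$, and $Z\ge12e^{-2}>\pi/2$. The maximum principle on $[0,1]\times[0,1]$ gives $\theta\le Z$, which proves \eqref{angle}.

\emph{Step 3: a height bound.} Comparison with the grim reaper
\[
U_0(1/2)+\pi t-\pi^{-1}\log\cos\pi(y-1),\qquad |y-1|<1/2,
\]
gives $U(1,t)\le b_0:=|U_0(1/2)|+\pi$ for $t\le1$. Let $b\ge b_0$. Choose a smooth $\Psi$ with $0\le\Psi''\le1$, $\Psi=0$ on $(-\infty,b]$ and $\Psi'=1$ on $[b+2,\infty)$. Let $E(t)=\int_0^1\Psi(U)\,dy\ge0$. Then
\[
E(0)\le\int_0^\infty(U_0-b)_+\,dy=\int_b^\infty q .
\]
Integrating by parts and using $p\arctan p\ge\frac\pi2p-1$ for $p\ge0$, we find
\[
E'=-\int_0^1\Psi''(U)|U_y|\arctan|U_y|\,dy\le1-\frac\pi2\Psi'(U(0,t)).
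\]
So $E'<-1/2$ as long as $U(0,t)\ge b+2$. Therefore
\begin{equation}\label{height}
U(\cdot,t)\le b+2\qquad\text{if } b\ge b_0\ \text{ and }\ 2\int_b^\infty q\le t\le1 .
\end{equation}
In particular $U^j(\cdot,t)\le x_*(t)$ for a non-increasing function $x_*:(0,1]\to\R$ independent of $j$.

\emph{Step 4: curvature bounds and the limit.} Fix $X=(x_0,y_0)$ and let $\ell=\sigma q(x_0)$, where $\sigma=\min\{1/4,\pi/(16C_*)\}$. In $B(X,\ell)$ we have $q(x)\ge q(x_0)/2$. If $|y_0|\le\ell$, then \eqref{angle} gives $|\theta|\le\pi/4$ in this ball. If $\pm y_0>\ell$, then $|\theta\mp\pi/4|\le\pi/4$ in it. So in each case the normal $\nu=(\cos\theta,\sin\theta)$ satisfies $\langle\nu,e\rangle\ge1/\sqrt2$ in $B(X,\ell)\times[0,1]$, for a fixed unit vector $e$.

For large $j$, $\Gamma_0^j$ coincides in this ball with $\Gamma_0$, whose curvature is bounded together with all its derivatives. By (E2),
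\[
|\nabla^mA|\le C_m\,q(x_0)^{-m-1}\qquad\text{on }\Gamma^j_t\cap B(X,\ell/2),\quad 0\le t\le1,
\]
for large $j$, with $C_m$ independent of $X$. Each $\Gamma^j_t$ consists of two monotone arcs, so its length is locally uniformly bounded. Hence a subsequence converges locally smoothly in $\R^2\times[0,1]$ to a proper flow $\Gamma_t$ starting at $\Gamma_0$. It satisfies
\[
|\wA|\le C/q(x)\le2C\omega(x),\qquad \Gamma_t\subset\{x\le x_*(t)\}\quad(t>0).
\]

Each integral curve of the field $V$ which starts on $\Gamma_0$ exists for a short time. It then exists up to $t=1$, because the curvature is bounded on $[s,1]$ for each $s>0$. These curves define a smooth MCF $\wF$ starting at $F_0$, with $\wF(\cdot,t)$ taking values in $\Gamma_t$. Since $x$ is bounded above on $\Gamma_t$ for $t>0$, both $\Gamma_t$ and $\wF$ differ from the flow of Step 1.

Finally, if $\omega(r)=e^r$, then $q\le Ce^{-x}$. By \eqref{height} we can take $x_*(t)=C+\log(1/t)$, and so $|\wA|\le C/t$.
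\end{proof}

\section{Non-uniqueness for entire graphs}

It suffices to prove Theorem \ref{graphs} for $n=2$, since solutions can be extended to be constant in further variables. The region below our initial graph contains a wall along the positive $x$-axis, which becomes higher and thinner as $x\to\infty$, and a row of thick towers on the wall. If the wall is cut off far away, a hole enters from above and runs along a staircase, over the towers, down to a fixed point. If instead the far end is made thick, each section of the wall survives long enough for a tower to thicken the section before it, and the same point stays below the graph.

We write a point $(x,y,z)\in\R^3$ as $(\zeta;y)$ with $\zeta=(x,z)$, and identify $\zeta$ with $(\zeta;0)$. For a smooth solution $u$ of \eqref{gmcf} on $\R^2\times[0,\infty)$, put
\[
\Omega_t^-=\{z<u(x,y,t)\},\qquad\Omega_t^+=\{z>u(x,y,t)\}.
\]
We use the avoidance principle in the following form.

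\begin{lem}\label{barrier}
Let $\Omega_t$ be one of the two families $\Omega^\pm_t$. Let $\mathcal K_t$, $a\le t\le b$, be compact sets, continuous in the Hausdorff distance, with $\mathcal K_a\subset\Omega_a$. Suppose that for each $t>a$ and each $X\in\partial\mathcal K_t\setminus\Omega_t$ there is a smooth function $\varphi$ near $(X,t)$ such that $\mathcal K_s=\{\varphi(\cdot,s)\le0\}$ near $X$ for $s\le t$ close to $t$, and
\begin{equation}\label{strict}
D\varphi\neq0,\qquad\partial_t\varphi>\tr_{(D\varphi)^\perp}D^2\varphi\qquad\text{at }(X,t).
\end{equation}
Then $\mathcal K_t\subset\Omega_t$ for all $t\in[a,b]$.
\end{lem}

\begin{proof}
Otherwise there is a first time $t>a$ at which the inclusion fails. Then $\mathcal K_t\subset\overline{\Omega_t}$, and some $X\in\partial\mathcal K_t$ lies on the graph. Near $(X,t)$ and for times $s\le t$, the function $\varphi$ is non-negative on the graph, and it vanishes at $(X,t)$. So the tangent plane there is $(D\varphi)^\perp$, and the left side of \eqref{chain} is non-positive. This contradicts \eqref{strict}.
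\end{proof}

Taking $\varphi=|X-X_0|^2+5t-\varepsilon^2$, we obtain
\begin{equation}\label{ball}
\overline B(X_0,\varepsilon)\subset\Omega_0\quad\Longrightarrow\quad\overline B\big(X_0,\sqrt{\varepsilon^2-5t}\,\big)\subset\Omega_t\quad\text{for }5t<\varepsilon^2 .
\end{equation}
In particular, if $\varepsilon\le1$ and $u(\cdot,0)>m+1$ on the closed disc of radius $\varepsilon$ about $(x,0)$, then
\begin{equation}\label{persist}
u(x,y,t)>m\qquad\text{for }|y|\le\varepsilon/2,\quad 0\le t\le\varepsilon^2/10 .
\end{equation}

The next lemma says that a wall which survives near a tower gains a definite thickness, however thin it was. The barrier is a familiar one from proofs of the parabolic strong maximum principle.

\begin{lem}\label{thicken}
For each $\tau>0$ there is $d(\tau)>0$ with the following property. Let $|\zeta_0-\zeta_1|\le30$. Suppose that $\{|\zeta-\zeta_0|\le1,\ |y|\le1\}\subset\Omega^-_0$, and that the closed unit neighbourhood of the segment $[\zeta_0,\zeta_1]$ in the plane $\{y=0\}$ lies in $\Omega_t^-$ for $0\le t\le\tau$. Then $(\zeta_1;y)\in\Omega_\tau^-$ for $|y|\le d(\tau)$.
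\end{lem}

\begin{proof}
Let $\alpha(t)=\zeta_0+(t/\tau)(\zeta_1-\zeta_0)$, $a=30/\tau$ and $N=(a+4)^2$. Put
\[
e=\zeta-\alpha(t),\qquad p=1-|e|^2,\qquad\sigma=\tfrac12\exp(-Nt),\qquad g=\sigma p^2,
\]
and let $\mathcal K_t=\{|e|\le1,\ |y|\le g\}$. Then $\mathcal K_0\subset\Omega_0^-$, and the boundary points with $y=0$ lie in $\Omega_t^-$.

At the other boundary points $p>0$, and we take $\varphi=|y|-g$. Condition \eqref{strict} becomes $g_t<a^{ij}g_{ij}$, where $a^{ij}=\delta_{ij}-g_ig_j/(1+|Dg|^2)$. Since $|Dg|=4\sigma p|e|\le1$, the eigenvalues of $(a^{ij})$ lie in $[1/2,1]$. From $D^2g=\sigma(8e\otimes e-4pI)$ we get
\[
a^{ij}g_{ij}\ge\sigma(4|e|^2-8p)=\sigma(4-12p),\qquad g_t\le\sigma(4ap-Np^2).
\]
Hence
\[
a^{ij}g_{ij}-g_t\ge\sigma\big(Np^2-4(a+3)p+4\big)>\sigma\big((a+3)p-2\big)^2\ge0 .
\]
Lemma \ref{barrier} gives the result with $d(\tau)=\frac12\exp(-N\tau)$.
\end{proof}

In the other direction, a hole can move through a thin wall with speed of order $1/t$. Note that this speed is not integrable at $t=0$.

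\begin{lem}\label{hole}
Let $0<s<t_*\le1/100$. Let $\alpha:[s,t_*]\to\{y=0\}$ be a piecewise smooth path with $|\alpha'(t)|\le1/(20t)$. Suppose that $\{|\zeta-\alpha(s)|\le1,\ y\in\R\}\subset\Omega_s^+$, and that
\begin{equation}\label{thin}
\{|\zeta-\alpha(t)|\le2,\ |y|\ge t\}\subset\Omega_0^+\qquad\text{for all }t\in[s,t_*].
\end{equation}
Then $(\zeta;0)\in\Omega^+_{t_*}$ whenever $|\zeta-\alpha(t_*)|\le1/2$.
\end{lem}

\begin{proof}
Write $\varrho=|\zeta-\alpha(t)|$. If $\varrho\le1$, the closed unit balls centred at $(\zeta;\pm(1+t))$ lie in $\Omega_0^+$ by \eqref{thin}. Since $\sqrt{1-5t}\ge1-5t$, \eqref{ball} gives $(\zeta;\pm6t)\in\Omega_t^+$. Let
\[
\varphi=\varrho-\frac12-\frac{y^2}{12t},\qquad\mathcal K_t=\{\varphi\le0,\ |y|\le6t\}.
\]
On $\mathcal K_t$ we have $\varrho\le\frac12+3t\le1$. So $\mathcal K_s\subset\Omega_s^+$, and the boundary points with $|y|=6t$ lie in $\Omega_t^+$. At the other boundary points $\varrho\ge1/2$ and $|y|<6t$, so
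\[
\tr_{(D\varphi)^\perp}D^2\varphi=\frac1\varrho-\frac1{6t\,\big(1+(y/6t)^2\big)}\le2-\frac1{12t}<-\frac1{20t}\le\partial_t\varphi .
\]
At a corner of $\alpha$ we use the piece on the left, which is all that Lemma \ref{barrier} requires. That lemma gives $\mathcal K_{t_*}\subset\Omega^+_{t_*}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{graphs}]
\emph{Step 1: the initial function.} We define thicknesses $\varepsilon_k$ and heights $m_k$, and always write $\tau_k=\varepsilon_k^2/10$. Let $\varepsilon_0=\varepsilon_1=1/4$, so that $\tau_0=1/160$, and let $m_{-1}=0$. For $k=0,1,2,\dots$ define, in this order,
\begin{equation}\label{parameters}
\begin{aligned}
d_k&=\min\{d(\tau_{k+1}),\varepsilon_k/2\},&\qquad m_k&=\max\{2/d_k,\,3m_{k-1}\},\\
L_k&=4m_k-m_0+10(k+1),&\varepsilon_{k+2}&=\tfrac12\tau_0\,e^{-20L_k}.
\end{aligned}
\end{equation}
Then $m_k\ge16$, and $\varepsilon_k$ is non-increasing. The bases of the walls and the towers are the rectangles
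\[
W_k=[10k-2,10k+12]\times[-\varepsilon_k,\varepsilon_k],\qquad T_k=[10k+29,10k+31]\times[-1,1]
\]
in the $(x,y)$-plane. They have the open neighbourhoods
\[
W_k'=(10k-3,10k+13)\times(-2\varepsilon_k,2\varepsilon_k),\qquad T_k'=(10k+28,10k+32)\times(-2,2).
\]
Choose $b_k\in C_c^\infty(W_k'\cup T_k')$ with $0\le b_k\le3m_k$ and $b_k=3m_k$ on $W_k\cup T_k$. The sum
\[
u_0=\sum_{k\ge0}b_k
\]
is locally finite, hence smooth.

Choose also $\hat b_j\in C_c^\infty(\{x>10j-2\})$ with $\hat b_j\ge0$ and $\hat b_j=3m_j$ on $[10j-1,10j+31]\times[-1,1]$. For $\mu\in[0,1]$, let $u^{j,\mu}$ be the solution given by (E1) with initial value
\[
\sum_{k=0}^jb_k+\mu\,\hat b_j .
\]
This initial value equals $u_0$ on $\{x<10j-2\}$. We will show that for every $j$,
\begin{equation}\label{gap}
u^{j,0}(25,0,\tau_0)<m_0-\tfrac12,\qquad u^{j,1}(25,0,\tau_0)>m_0 .
\end{equation}

\emph{Step 2: the upper bound for $u^{j,0}$.} Put $z_{-1}=m_0$ and $z_k=4m_k$ for $k\ge0$. In the $(x,z)$-plane, let $\gamma_k$ be the vertical segment from $(10k+25,z_{k-1})$ to $(10k+25,z_k)$, followed by the horizontal segment to $(10k+35,z_k)$. Together these form a staircase $\gamma$ starting at $(25,m_0)$, which we parametrize by arc length. The length of $\gamma_0\cup\dots\cup\gamma_k$ is $L_k$.

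We claim that
\begin{equation}\label{clear}
\operatorname{dist}((x,z),\gamma_k)\le2,\quad|y|\ge2\varepsilon_{k+2}\quad\Longrightarrow\quad z>u_0(x,y).
\end{equation}
Indeed, $10k+23\le x\le10k+37$. This strip meets $W_i'$ only if $i\ge k+2$, and then $|y|\ge2\varepsilon_i$. So $(x,y)$ lies in no $W_i'$. The strip meets $T_i'$ only if $i=k$. If $(x,y)\notin T_k'$, then $u_0(x,y)=0<m_0-2\le z$. If $(x,y)\in T_k'$, then $x>10k+28$, so $(x,z)$ is within distance $2$ of the horizontal segment. Then $z\ge4m_k-2>3m_k\ge u_0(x,y)$. This proves \eqref{clear}.

Now run down the staircase from infinity, by setting
\[
\alpha(t)=\gamma\Big(\frac1{20}\log\frac{\tau_0}t\Big),\qquad0<t\le\tau_0 .
\]
Then $|\alpha'|=1/(20t)$. If $\alpha(t)\in\gamma_k$, then $t\ge\tau_0e^{-20L_k}=2\varepsilon_{k+2}$. Since $u^{j,0}(\cdot,0)\le u_0$, \eqref{clear} shows that $u^{j,0}$ satisfies \eqref{thin} for all $t\in(0,\tau_0]$. Moreover $u^{j,0}$ is bounded, while the height of $\alpha(s)$ tends to infinity as $s\to0$. So the other hypothesis of Lemma \ref{hole} holds for small $s$. As $\alpha(\tau_0)=(25,m_0)$, the lemma gives the first inequality in \eqref{gap}.

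\emph{Step 3: the lower bound for $u=u^{j,1}$.} Let $I_k=[10k,10k+30]$. We prove by downward induction on $k=j,j-1,\dots,0$ that
\begin{equation}\label{survive}
u(x,0,t)>m_k\qquad\text{for }x\in I_k,\quad0\le t\le\tau_k .
\end{equation}
The case $k=0$ gives the second inequality in \eqref{gap}. The case $k=j$ follows from \eqref{persist}, since $u(\cdot,0)\ge\hat b_j$.

Let $k<j$ and assume \eqref{survive} for $k+1$. Since $u(\cdot,0)\ge3m_k>2m_k+2$ on $W_k\cup T_k$, \eqref{persist} gives
\begin{equation}\label{ends}
\begin{gathered}
u(x,y,t)>2m_k+1\qquad\text{for }|y|\le\varepsilon_k/2,\quad 0\le t\le\tau_k,\\
x\in[10k-1,10k+11]\cup\{10k+30\}.
\end{gathered}
\end{equation}
We have $m_{k+1}\ge2m_k+1$ and $\tau_{k+1}\le\tau_k$. So \eqref{ends} and the induction hypothesis give
\begin{equation}\label{early}
u(x,0,t)>2m_k+1\qquad\text{for }x\in[10k-1,10k+31],\quad0\le t\le\tau_{k+1}.
\end{equation}
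Apply Lemma \ref{thicken} with $\tau=\tau_{k+1}$, $\zeta_0=(10k+30,2m_k)$ and $\zeta_1=(x,2m_k)$, where $x\in I_k$. Its first hypothesis holds because $u(\cdot,0)\ge3m_k$ on $T_k$, and its second holds by \eqref{early}. We obtain
\begin{equation}\label{thick}
u(\cdot,\tau_{k+1})>2m_k\qquad\text{on }I_k\times[-d_k,d_k].
\end{equation}

Let $\lambda=\pi/(2d_k)$. The grim reaper
\[
G=2m_k-\lambda t+\lambda^{-1}\log\cos\lambda y
\]
solves \eqref{gmcf} on $I_k\times(-d_k,d_k)\times[\tau_{k+1},\tau_k]$. It is at most $2m_k$, and it tends to $-\infty$ as $|y|\to d_k$. By \eqref{thick} it lies below $u$ at $t=\tau_{k+1}$, and by \eqref{ends} it lies below $u$ over both endpoints of $I_k$. The comparison principle gives
\[
u(x,0,t)\ge2m_k-\lambda\tau_k>2m_k-2/d_k\ge m_k
\]
for $x\in I_k$ and $\tau_{k+1}\le t\le\tau_k$. Together with \eqref{early}, this proves \eqref{survive}.

\emph{Step 4: conclusion.} Let $a\in[m_0-\frac12,m_0]$. By (E1), $u^{j,\mu}(25,0,\tau_0)$ is continuous in $\mu$. By \eqref{gap} there is $\mu_j\in[0,1]$ with $u^{j,\mu_j}(25,0,\tau_0)=a$. By (E3), a subsequence of $u^{j,\mu_j}$ converges to a solution $u^a\in C^\infty(\R^2\times[0,\infty))$ of \eqref{gmcf} with
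\[
u^a(\cdot,0)=u_0,\qquad u^a(25,0,\tau_0)=a .
\]
Different values of $a$ give different solutions.
\end{proof}

\end{document}
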